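\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\DD}{\mathbb D}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
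\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Bulk Universality for the Barab\'asi--Albert Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the adjacency matrix of the Barab\'asi--Albert preferential attachment graph on $n$ vertices, in which each new vertex brings a fixed number $m$ of edges. For large $m$, we prove that the bulk eigenvalues, seen from an energy averaged over a window of length $n^{-1+\varepsilon}$, converge to the $\Sine$ process, and that their empirical gap distribution converges to that of the GOE. For these $m$, this confirms a numerical prediction of Bandyopadhyay and Jalan. We also prove a local law and the delocalization of every bulk eigenvector.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
This article determines the local eigenvalue statistics in the bulk of the preferential attachment graph of Barab\'asi and Albert \cite{BA99}, when the number $m$ of edges per vertex is a large constant. We show that the spectrum follows its limiting density down to the scale $n^{-1+\varepsilon}$ and that the eigenvectors are delocalized (Theorem~\ref{t:local}). We then show that the local statistics are those of the Gaussian Orthogonal Ensemble (Theorem~\ref{t:main}).

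The spectrum of this graph has been simulated since \cite{FDBV01,GKK01}, and its density is far from a semicircle. Bandyopadhyay and Jalan \cite{BJ07,JB07} nevertheless found numerically that its level spacings agree with the GOE. Rigorous work has concerned the extreme eigenvalues and the global law. The top eigenvalues are determined by the top degrees \cite{FFF05}, and their eigenvectors are localized \cite{MV18}. The graph has a local limit \cite{BBCS14,GHHR22}, and hence a limiting spectral measure. For $m=1$ this measure has a dense set of atoms \cite{BES12}. For larger $m$, Montealegre and Vu \cite{MV18} list even the absence of atoms as open.

Bulk universality is known for several other sparse graphs. For Erd\H{o}s--R\'enyi graphs it was proved at polynomial mean degree in \cite{EKYY12,HLY15} and at polylogarithmic mean degree by Henheik and Knowles \cite{HK26}. Bourgade, Cipolloni, Henheik, Huang, and Knowles \cite{BCHHK26} reached every diverging mean degree, with the energy averaged over a fixed interval. For random regular graphs it was proved at growing degree in \cite{BHKY17,BH26}, and at fixed degree and fixed energy by He, Huang, and Wang \cite{HHW26} and in \cite{OAI26}. These theorems need either a diverging mean degree or a regular graph. The Barab\'asi--Albert graph has bounded mean degree and a degree distribution of infinite variance. Its vertices are not exchangeable, and the Green function of its local limit is random and not explicit.

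The proof has two parts. First, we show that the empirical law of the diagonal resolvent entries nearly solves the tree recursion of Abou-Chacra, Anderson, and Thouless \cite{AAT73}, and that this recursion is stable for large $m$. Local resampling was used for regular graphs in \cite{BHY19}, and stability on infinite trees was studied in \cite{Kle98,ASW06,AB23}. Second, we use the high-degree vertices, or hubs. Moving one edge from a hub to another hub turns out to be a small perturbation, even at the scale of the eigenvalue spacing. We therefore freeze the rest of the graph and integrate by parts in the rows of the hubs as if they were Gaussian. This gives the loop equations, which characterize $\Sine$ by a theorem of Bourgade and Huang \cite{BH26}. Conditioning on a large minor and working with the remaining rows is a technique used by Himwich \cite{Him26} for Wigner matrices, and in \cite{BCHHK26}. Loop equations are combined with a weak form of quantum ergodicity in \cite{Poly26}, as they are here.

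\subsection{Preferential Attachment Graphs, Limiting Objects}
We use the sequential form of the model \cite{BBCS14}.

\begin{definition}[Barab\'asi--Albert Graph]\label{d:graph}
Start from vertices $1$ and $2$, joined by $m$ edges. For $v=3,\dots,n$, add the vertex $v$ and attach $m$ edges to it, one at a time. Each edge goes to a vertex $u<v$ chosen with probability proportional to its current degree. We call $v$ the \emph{source} and $u$ the \emph{target} of the edge, and we call the edge an \emph{out-edge} of $v$. The resulting multigraph is $\cG$. Let $H$ be its adjacency matrix divided by $\sqrt m$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$. Set
\[
G(z)=(H-z)^{-1},\qquad \av{X}=n^{-1}\Tr X,\qquad M_n(z)=\av{G(z)}.
\]
\end{definition}

The graph converges locally in probability \cite[Theorem 1.5]{GHHR22}. Hence the empirical spectral measure of $H$ converges weakly in probability to a deterministic measure $\mu_m$ (see \cite{BSV17}). We write $M$ for its Stieltjes transform. The limit is a tree of mean degree $2m$, so $\mu_m([-L,L])\ge1-2L^{-2}$.

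\begin{definition}[GOE Limits]
We write $\Sine$ for the bulk limit of the GOE, normalized to have intensity $1/\pi$. The \emph{Gaudin--Mehta law} $\nu$ is its gap distribution, rescaled to have mean one. Equivalently, $\Sine$ has no point in $[0,\pi t]$ with probability $\int(s-t)_+\,\nu(ds)$.
\end{definition}

\subsection{Main Results}
In both theorems $L\ge1$ and $\varepsilon\in(0,1/10)$ are arbitrary, $m_0=m_0(L,\varepsilon)$ is a sufficiently large constant, and $n\to\infty$ with $m\ge m_0$ fixed.

\begin{theorem}\label{t:local}
On $[-L,L]$ the measure $\mu_m$ has a strictly positive Lipschitz density $\rho$, and
\[
\sup\big\{|M_n(E+\ii\eta)-M(E+\ii\eta)|:\ |E|\le L,\ n^{-1+\varepsilon}\le\eta\le1\big\}\to0
\]
in probability. With probability tending to one, every unit eigenvector $\psi$ of $H$ with eigenvalue in $[-L,L]$ satisfies $\|\psi\|_\infty^2\le n^{-1+\varepsilon}$.
\end{theorem}

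\begin{theorem}\label{t:main}
Let $I_n\subset[-L,L]$ be deterministic intervals of length at least $n^{-1+\varepsilon}$.
\begin{enumerate}
\item If $E$ is uniform on $I_n$ and independent of $\cG$, then the point process $\{n\pi\rho(E)(\lambda_\alpha-E)\}_{\alpha\le n}$ converges in distribution to $\Sine$, for the vague topology.
\item The empirical distribution of the gaps $n\rho(\lambda_\alpha)(\lambda_{\alpha+1}-\lambda_\alpha)$ with $\lambda_\alpha\in I_n$ converges weakly in probability to $\nu$.
\end{enumerate}
\end{theorem}

\begin{remark}
The limits are exact for each fixed $m\ge m_0$, and $[-L,L]$ contains all but a fraction $2L^{-2}+o(1)$ of the spectrum. Some lower bound on $m$ is necessary by \cite{BES12}. We do not determine the best one, and we do not remove the average over the energy.
\end{remark}

\subsection{Organization}
Section~\ref{s:prelim} collects the tools. Section~\ref{s:local} analyzes the tree recursion and proves Theorem~\ref{t:local}. Section~\ref{s:hubs} contains the integration by parts at the hubs, and Section~\ref{s:main} deduces Theorem~\ref{t:main}. Appendix~\ref{a:mf} treats a scalar equation which describes the limit of large $m$.

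\section{Preliminaries}\label{s:prelim}
Here we fix conventions, pass to a model with independent edges, and record the facts about resolvents and loop equations that are needed later.

\subsection{Notation and Conventions}
Given $L$ and $\varepsilon$, we choose small numbers $\delta_1,\delta_0,\delta$ and large integers $r,m$, in this order:
\[
1/m\ll1/r\ll\delta\ll\delta_0\ll\delta_1\ll\varepsilon .
\]
The constants $c,C$ may depend on $L$ but never on $m$. Constants in exponents are absolute. Logarithms and factors depending on $m$ or $r$ are absorbed into $n^{O(\delta)}$. A quantity is $o_m(1)$ if, for large $n$, it is bounded by a function of $m$ and $L$ that tends to zero as $m\to\infty$.

An event is \emph{very likely} if it fails with probability $O(n^{-D})$, where $D$ can be made as large as we wish by the choice of $r$ and $m$. For $z=E+\ii\eta$ we put
\[
\DD=\{z:\ |E|\le L+1,\ n^{-1+\delta_0}\le\eta\le1\},\qquad N=\min(n\eta,n^{\varepsilon/2}),\qquad \Lambda=n^{20\delta}.
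\]
On $\DD$ we have $n^{O(\delta)}N^{-c}\le N^{-c/2}$, which we use without comment. The coordinate vectors are $\be_i$, and $X_W$ is the $W\times W$ block of a matrix $X$.

\subsection{The P\'olya Urn Representation}
\begin{theorem}[Theorem 2.1 and Lemma 3.1, \cite{BBCS14}]\label{t:urn}
Let $\psi_1=1$, and let $\psi_v\sim\mathrm{Beta}(m,(2v-3)m)$ be independent for $v\ge2$. Put $S_v=\prod_{v<i\le n}(1-\psi_i)$ and $\varphi_v=\psi_vS_v$, so that $S_v=\sum_{u\le v}\varphi_u$. Given these variables, let the out-edges of each $v\ge2$ choose their targets independently, with probabilities
\[
p(v,u)=\varphi_u/S_{v-1},\qquad u<v.
\]
The resulting graph has the law of $\cG$. Moreover, for each $\theta>0$ there is $K$ such that, with probability at least $1-\theta$, we have $|S_v\sqrt{n/v}-1|\le\theta$ for all $K\le v\le n$.
\end{theorem}

Define
\[
x_v=\sqrt{v/n},\qquad w_v=x_v-x_{v-1},\qquad \xi_v=\varphi_v/w_v,\qquad \Xi_v=\xi_v+\xi_v^{-1}.
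\]
Then $\sum w_v=1$ and $1/2\le nx_vw_v\le1$. We give vertex $1$ a set of $m$ fictitious out-edges, which are not in the graph. We write $\sP$ and $\sE$ for probability and expectation when a vertex $v$ is drawn with probability $w_v$ and $e$ is a uniform out-edge of $v$. Subscripts are dropped under $\sE$.

\begin{lemma}\label{l:env}
On events of probability $1-o(1)$, depending only on $(\psi_v)$, the following hold.
\begin{enumerate}
\item $S_{v-1}/x_v\to1$ uniformly in $v\ge\log n$.
\item All $\xi_v$ and $S_v/x_v$ lie in $[n^{-\delta/4},n^{\delta/4}]$.
\item $\sE\,\Xi^{1000}\le C$ and $\sE(\xi-1)^2\le2/m$.
\item Conditionally on $(\psi_v)$, the empirical spectral measure converges to $\mu_m$ in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
Theorem~\ref{t:urn} gives (1), and shows that $\max_v|\log(S_v/x_v)|$ is tight. We have $\xi_v=(S_v/x_v)\tilde\psi_v$, where the variables $\tilde\psi_v=(v+\sqrt{v(v-1)})\psi_v$ are independent. Their moments of order $p\in[-m/2,m/2]$ are bounded in $v$, and converge to those of $\mathrm{Gamma}(m,1)/m$. Markov's inequality gives (2). Chebyshev's inequality gives (3), since $\sum w_v^2\to0$. Part (4) follows from the unconditional convergence.
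\end{proof}

From now on we condition on a sequence $(\psi_v)$ as in Lemma~\ref{l:env}, so the targets are independent. It suffices to prove the theorems under this conditioning. For $u<v<i$ and $v\ge\log n$,
\begin{equation}\label{e:rates}
p(v,u)=(1+o(1))\frac{\xi_uw_u}{x_v},\qquad p(i,v)=(1+o(1))\frac{\xi_vw_i}{x_v}.
\end{equation}

Call $v$ \emph{young} if $x_v\ge n^{-\delta}$, and \emph{old} otherwise. A \emph{witness} of an old vertex $v$ is a vertex $i\ge n/2$ with exactly one edge to $v$, all of whose other neighbors are young. Let $\mathcal D$ be the event that every $v$ has degree at most $n^{\delta}/x_v$ and every old $v$ has at least $n^{-\delta/2}/x_v$ witnesses. Both counts are sums of independent indicators. The first has mean at most $Cmn^{\delta/2}/x_v$, and the second has mean at least $n\varphi_v/4\ge n^{-\delta/4}/(8x_v)$. By Chernoff's bound, $\mathcal D$ is very likely.

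\subsection{Resolvents and the Mean-Field Equation}
Let $K$ be the resolvent of a real symmetric matrix at $z=E+\ii\eta$. For real vectors $p,q$ write $K_{pq}=p^TKq$. We use the following three facts.

\smallskip\noindent\textbf{(R1)} We have $\|Kp\|^2=\Im K_{pp}/\eta$, and hence $|\partial_\eta K_{pq}|\le(\Im K_{pp}\Im K_{qq})^{1/2}/\eta$. The function $\eta\Im K_{pp}$ increases with $\eta$, and $\Im K_{pp}/\eta$ decreases.

\smallskip\noindent\textbf{(R2)} If $X$ is an $n\times n$ matrix of rank at most $k$ and norm at most $2/\eta$, then $|X_{ij}|\le2N^{-1/2}$ for all $i,j$ outside a set of size $2knN^{-1/2}$. Indeed, let $\pi_i$ be the sum of the squared moduli of the $i$th coordinates of the $2k$ singular vectors. Then $|X_{ij}|\le2\sqrt{\pi_i\pi_j}/\eta$ and $\sum\pi_i\le2k$.

\smallskip\noindent\textbf{(R3)} Let $K^\sharp$ denote either $K$ or its complex conjugate, and let $Y=\eta KAK^\sharp$ for a diagonal matrix $A$. Let $\tilde K,\tilde Y$ be a second such pair, and let $W$ be a set of indices common to both. Add to both matrices a real symmetric $\Delta$ supported on $W\times W$, and mark the new quantities with a prime. The resolvent identity gives
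\[
K'_W-\tilde K'_W=(1-K'_W\Delta)(K_W-\tilde K_W)(1-\Delta\tilde K'_W),\qquad Y'_W=(1-K'_W\Delta)Y_W(1-\Delta K'^\sharp_W).
\]
Suppose that $\Delta$, $K'_W$ and $Y_W$ have norm at most $B\ge2$, and that $(K_W,Y_W)$ is within $\theta\le B^{-10}$ of $(\tilde K_W,\tilde Y_W)$. It follows that $(K'_W,Y'_W)$ is within $CB^{10}\theta$ of $(\tilde K'_W,\tilde Y'_W)$.

\smallskip
The next equation is of the effective-medium type used in \cite{DGMS03}. For $\Im z,\Im\gamma\ge0$, not both zero, let
\[
F_z(\gamma)=-\int_0^1\frac{x\,dx}{zx+\gamma}.
\]
\begin{lemma}\label{l:mf}
For $|E|\le L+1$ and $0\le\eta\le1$, the map $F_z$ has a unique fixed point $\gamma=\gamma(z)$. It is continuous in $z$, and $|\gamma|\le1$, $\Im\gamma\ge c$, $|1-F_z'(\gamma)|\ge c$.
\end{lemma}
The proof is in Appendix~\ref{a:mf}. We put $g(x)=-x/(zx+\gamma(z))$. Then $|g(x)|\le Cx$ and $F_z'(\gamma)=\int_0^1g^2x^{-1}dx$. We fix $c_0=c_0(L)>0$ such that $\Im g\ge2c_0$ on $[1/4,1]$.

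\subsection{The Loop Equation Criterion}
Write $s[w,w']=(s(w)-s(w'))/(w-w')$.
\begin{theorem}[Theorem 1.9 with $\beta=1$, \cite{BH26}]\label{t:BH}
For each $n$, let $s(w)=b+\sum_\alpha(t_\alpha-w)^{-1}$, where $b$ is real and $\{t_\alpha\}$ is a finite random configuration in $\mathbb R$. Let $\Omega_n$ be events of probability $1-o(1)$ such that $\one_{\Omega_n}s(w)$ has all moments. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\mathbb C\setminus\mathbb R$,
\[
\E\one_{\Omega_n}\Big[\big(1+s(w_1)^2+s'(w_1)\big)\prod_{j=2}^ps(w_j)+2\sum_{j=2}^p\partial_{w_j}s[w_1,w_j]\prod_{l\ne1,j}s(w_l)\Big]
=o(1)\Big(1+\E\one_{\Omega_n}\max_j|s(w_j)|^{p+1}\Big).
\]
Then $\{t_\alpha\}$ converges in distribution to $\Sine$.
\end{theorem}

\section{The Local Law}\label{s:local}
Section~\ref{ss:setup} states four results about the diagonal of the resolvent, and Section~\ref{ss:boot} deduces Theorem~\ref{t:local} from them. The remaining subsections prove the four results.

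\subsection{Setting up the Recursion}\label{ss:setup}
Fix $z\in\DD$ and one of the two meanings of $\sharp$. An \emph{observable} is a diagonal matrix $A$ with entries in $[-1,1]$, such that $A_{ii}$ depends only on the out-edges of $i$. When $\eta>n^{-1/2}$ we allow only the identity. Let $G^e$ be the resolvent after the edge $e$ is deleted. For an out-edge $e$ of $v$, set $Z_e=(x_v,\xi_v,a_v,b_e,y_v,\hat y_e)$, where
\[
a_v=G_{vv},\qquad b_e=G^e_{vv},\qquad y_v=\eta(GAG^\sharp)_{vv},\qquad\hat y_e=\eta(G^eAG^{e\sharp})_{vv}.
\]
By (R1), $|y_v|\le\Im a_v$ and $|\hat y_e|\le\Im b_e$.

Now keep the graph fixed and make independent auxiliary choices. Draw targets $u_1,\dots,u_m$ from $p(v,\cdot)$ (none if $v=1$). Select each edge $e'$ with source $i>v$ with probability $p(i,v)$. Put
\begin{equation}\label{e:rec}
\begin{aligned}
\sigma&=\frac1m\Big(\sum_ka_{u_k}+\sum_{e'\text{ selected}}b_{e'}\Big),& a^*&=-\frac1{z+\sigma},\\
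\Theta&=\frac1m\Big(\sum_ky_{u_k}+\sum_{e'\text{ selected}}\hat y_{e'}\Big),& y^*&=a^*a^{*\sharp}(\eta+\Theta).
\end{aligned}
\end{equation}
Define $b^*$ and $\hat y^*$ in the same way with the term $k=1$ left out, and let $Z^*_e=(x_v,\xi_v,a^*,b^*,y^*,\hat y^*)$. From now on $\sP$ includes the auxiliary choices, while $\sP_v,\sE_v,\Var_v$ refer to these choices alone.

Let $\cA_z$ be the event that $\mathcal D$ holds and all entries of $G$ and of every $G^e$ have modulus at most $\Lambda$. The graph is \emph{self-consistent} at $z$ if it lies in $\cA_z$ and the $\sP$-laws of $Z$ and $Z^*$ are within $N^{-c_*}$ in the bounded Lipschitz distance. Here $c_*$ is a small absolute constant.

\begin{proposition}\label{p:cavity}
The probability that $\cG$ lies in $\cA_z$ but is not self-consistent at $z$ is at most $2\PP(\cA_z^c)+e^{-N^c}$.
\end{proposition}

\begin{definition}[Regularity]
For $k\in\{1,2\}$, the graph is \emph{$k$-regular} at $z$ if
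\[
\sP\big(x\ge\tfrac14,\ \min(\Im a,\Im b)\le c_0/k\big)\le\tfrac1{100},\qquad
\sE[\xi;\ \Im a\le t]\le kmt^{1/4}\quad\text{for all }t\ge\Lambda^{-2}.
\]
\end{definition}
By (R1), a graph that is $1$-regular at $E+\ii\eta$ is $2$-regular at $E+\ii\eta'$ for all $\eta'\in[\eta/2,\eta]$. The next two lemmas are deterministic.

\begin{lemma}\label{l:nonlinear}
Suppose the graph is self-consistent at $z$, and that it is $2$-regular at $z$ or $\eta=1$. Then it is $1$-regular at $z$, and
\[
\sE|a-g|+\sE|b-g|+\sE\min(1,|a^*-g|+|b^*-g|)=o_m(1).
\]
\end{lemma}

\begin{lemma}\label{l:linear}
Suppose the graph is self-consistent and $2$-regular at $z$. If $G^\sharp=G$, then $\sE|y|\le C\eta+N^{-c}$. If $G^\sharp=\overline G$, then $\sE|y-\kappa\Im a|\le C\eta+N^{-c}$ for some $\kappa\in[-1,1]$.
\end{lemma}

A \emph{ladder} for $z$ is a sequence of heights $1=\eta_1>\dots>\eta_k=\eta$ with $\eta_{j+1}\ge\eta_j/2$ and $k\le\log_2n$. We write $G^{(J)}$ for the resolvent after the vertex set $J$ is deleted.

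\begin{lemma}\label{l:bounds}
Fix a ladder for $z$. It is very likely that, if the graph is $1$-regular at every $E+\ii\eta_j$, then the following hold.
\begin{enumerate}
\item After any deletion of at most $r$ vertices and at most one edge, all resolvent entries at $E+\ii\eta'$ have modulus at most $\Lambda$, for all $\eta'\in[\eta/2,1]$.
\item If $J,J_0$ are disjoint, $|J\cup J_0|\le r$, and all vertices of $J$ are young, then $\Im G^{(J_0)}(z)_J\succeq n^{-O(\delta)}$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{t:local}}\label{ss:boot}
\begin{proposition}\label{p:all}
For each $z\in\DD$ and each observable, the conclusions of Lemmas~\ref{l:nonlinear}, \ref{l:linear} and \ref{l:bounds} are very likely. It is also very likely that, simultaneously on $\DD$,
\begin{equation}\label{e:apriori}
\max_{i,j}|G_{ij}|\le2\Lambda,\qquad c\le\Im M_n\le|M_n|\le C,\qquad|M_n'|\le C+N^{-c}/\eta.
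\end{equation}
\end{proposition}
\begin{proof}
Fix a ladder, and let $p_j$ be the probability that $1$-regularity fails at one of the first $j$ heights. At height one, $\cA_z=\mathcal D$. So $p_1=O(n^{-D})$, by Proposition~\ref{p:cavity} and Lemma~\ref{l:nonlinear}.

Outside probability $p_j+O(n^{-D})$, the graph is $2$-regular at height $\eta_{j+1}$ and lies in $\cA_{E+\ii\eta_{j+1}}$, by Lemma~\ref{l:bounds}. The same two results then give $p_{j+1}\le3p_j+O(n^{-D})$. Since $3^k\le n^2$, regularity along the whole ladder is very likely. Lemma~\ref{l:bounds} and Proposition~\ref{p:cavity}, now for the given observable, prove the first claim.

Note that $x_vw_v\le1/n\le2w_v$. The bounds on $M_n$ therefore follow from regularity and from $\sE|a|\le C$. If $A$ is the identity and $G^\sharp=G$, then $\eta M_n'=n^{-1}\sum y_v$, so Lemma~\ref{l:linear} bounds $M_n'$. A union bound over a grid of mesh $n^{-10}$ makes these estimates simultaneous.
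\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
We have $M_n\to M$ in probability, locally uniformly in the upper half-plane. By \eqref{e:apriori}, $|M'|\le C$ and $\Im M\ge c$ for $|E|\le L+1$ and $0<\eta\le1$. So $M$ has a Lipschitz extension to $\eta=0$, and $\rho=\pi^{-1}\Im M$ is as claimed.

Integrating \eqref{e:apriori} gives $|M_n(E+\ii\eta)-M_n(E+\ii\eta')|\le C|\eta-\eta'|+o(1)$ on $\DD$. We let $n\to\infty$ and then $\eta'\to0$, and obtain
\begin{equation}\label{e:local}
\sup_{\DD}|M_n-M|\to0\quad\text{in probability}.
\end{equation}
Finally, a unit eigenvector with eigenvalue $\lambda$ satisfies $|\psi(v)|^2\le\eta\Im G_{vv}(\lambda+\ii\eta)$. Take $\eta=n^{-1+\delta_0}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:cavity}}
Let $R=\lceil N^{c_1}\rceil$, where $c_1$ is a small absolute constant. We resample the edges at $R$ vertices of $\cG$, and compute the new resolvent at these vertices in two ways.

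\smallskip\noindent\emph{Step 1: resampling.}
Draw $e_1,\dots,e_R$ from $\sP$, independently of each other and of $\cG$. Let $V=\{v_1,\dots,v_R\}$ be their sources. With probability $1-o(1)$ the $v_j$ are distinct and satisfy $x_{v_j}\ge R^{-2}$. If this fails, set $\cG'=\cG$.

Otherwise, delete the out-edges of $V$. Give every other edge with target in $V$ a new target, drawn from its law conditioned to avoid $V$. Call this graph $\cB$. To obtain $\cG'$ from $\cB$, draw new targets for the out-edges of $V$, and move each edge of $\cB$ with source $i$ to $v\in V$ with probability $p(i,v)\one_{v<i}$. Then $\cG'$ has the law of $\cG$, and is independent of $(e_j)$.

We call the new targets and the moved edges \emph{items}. An edge item is regarded as an edge of $\cB$, with two endpoints. Each $p(i,v_j)$ is at most $n^{\delta-1}R^4$. Hence, with failure probability $o(1)$, we may couple the items with independent auxiliary choices for $e_1,\dots,e_R$, where $u_1$ is the new target of $e_j$. Given $V$, these choices are independent of $\cG$ and $\cB$. Given $\cG$, the resulting vectors $Z^*_{e_j}(\cG)$ are independent copies of $Z^*(\cG)$.

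\smallskip\noindent\emph{Step 2: the items decouple.}
Condition on $\cG\in\cA_z$. Then $\cB$ differs from $\cG$ in at most $R^4$ edges. By \eqref{e:rates}, there are at most $R^4$ items with probability $1-o(1)$.

Let $B$ be a set of at most $nN^{-1/3}$ vertices. It has $\sP$-mass at most $N^{-1/6}$. By the degree bound, it meets at most $3n^{1+\delta}N^{-1/6}$ edges of $\cG$ or of $\cB$, and these edges have $\sP$-mass at most $n^{\delta}N^{-1/12}$. By \eqref{e:rates}, if $B$ is determined by $\cG$, $V$ and $\cB$, then
\begin{equation}\label{e:hit}
\text{the expected number of items meeting $B$ is at most }N^{-1/13}.
\end{equation}

In the matrix of $\cB$, give the isolated vertices of $V$ the diagonal entry $L+2$. Let $K$ be its resolvent, and let $Y=\eta KA(\cG)K^\sharp$. Apply (R2) to $K-G$ and to $Y-\eta GAG^\sharp$. Let $B_0$ consist of the two exceptional sets, the set $V$, and the endpoints of the altered edges. By \eqref{e:hit}, no item meets $B_0$, with probability $1-o(1)$.

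For $i\notin B_0$ we have $|K_{ii}|\le2\Lambda$. By (R1), the $i$th rows of $K$ and $Y$ then have squared norm at most $2\Lambda n/N$. So the set
\[
B_i=\{i\}\cup\{j:|K_{ij}|+|Y_{ij}|>N^{-1/4}\}
\]
has at most $nN^{-1/3}$ elements. We apply \eqref{e:hit} to these sets, and use the independence of the auxiliary choices. Outside probability $O(R^4N^{-1/13})=o(1)$, no item meets $B_i$ for an endpoint $i$ of another item.

\smallskip\noindent\emph{Step 3: the recursion.}
Suppose that the events above hold and that $\cG'\in\cA_z$. Let $W$ consist of $V$ and the endpoints of the items. Form the disjoint union of $V$ and of one copy of $\cB\setminus V$ for each item, and place each item in its own copy. The corresponding blocks $\tilde K_W,\tilde Y_W$ are within $|W|N^{-1/4}$ of $K_W,Y_W$.

Apply (R3) with the matrix $\Delta$ that turns $\cB$ into $\cG'$. In the disjoint union, $\Delta$ attaches each $v_j$ by single edges to separate copies. There the Schur complement formula gives \eqref{e:rec} exactly, with the inputs computed in $\cB$ and with $\eta A_{v_jv_j}$ in place of $\eta$. The same argument applies to $\cG'$ with $e_j$ deleted.

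Since the items avoid $B_0$, the inputs computed in $\cB$ are within $n^{O(\delta)}N^{-1/2}$ of those computed in $\cG$. For an edge item this uses (R3) on its two endpoints. Replacing $A(\cG)$ by $A(\cG')$, and $A_{v_jv_j}$ by $1$, costs $O(\eta\Lambda^2R^4)$ and is needed only when $\eta\le n^{-1/2}$. All outputs are $O(\Lambda)$, so for small $c_1$ we obtain
\begin{equation}\label{e:match}
|Z_{e_j}(\cG')-Z^*_{e_j}(\cG)|\le(\Lambda R)^CN^{-1/4}\le1/R\qquad(j\le R).
\end{equation}
Applying (R2) and (R3) to the pair $\cG,\cG'$ also gives $|Z_e(\cG')-Z_e(\cG)|\le1/R$, for all $e$ outside a set of $\sP$-mass $1/R$.

\smallskip\noindent\emph{Step 4: sampling.}
The vectors $Z_e$ have ten real coordinates. Cover the region where all of these are at most $2\Lambda$ in modulus by at most $R^{1/5}$ cubes of side $R^{-1/100}$, and regard the complement as one more cell. Call a sample of size $R$ \emph{typical} if the frequency of every cell is within $R^{-1/3}$ of its probability. By Hoeffding's inequality, an independent sample is typical outside probability $e^{-R^{1/4}}$.

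Suppose that both samples in \eqref{e:match} are typical. Then Step 3 shows that the laws of $Z(\cG)$, $Z(\cG')$ and $Z^*(\cG)$ are within $CR^{-1/100}$ of each other. So $\cG$ is self-consistent, with $c_*=c_1/200$.

Hence, given any $\cG\in\cA_z$ that is not self-consistent, there is probability at least $1/2$ that $\cG'\notin\cA_z$ or that $(Z_{e_j}(\cG'))_j$ is not typical. By Step 1, this event has unconditional probability at most $\PP(\cA_z^c)+e^{-R^{1/4}}$. \qed

\subsection{Stability of the Recursion}
Let $\chi$ be the indicator that $v\ge\log n$ and that all six entries of $Z^*$ have modulus at most $2\Lambda$. Suppose that a function $f$ and its Lipschitz constant are bounded by $n^{O(\delta)}$ on the region where all six entries are at most $2\Lambda$. After a cutoff, self-consistency gives
\begin{equation}\label{e:transfer}
|\sE f(Z)-\sE\chi f(Z^*)|\le N^{-c}.
\end{equation}
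In particular $\sP(\chi=0)\le N^{-c}$. In formulas involving $\sE_v$, the symbols $x,\xi,\Xi$ refer to a vertex $v\ge\log n$, and $x'$ is the first coordinate under an inner $\sE$.

\begin{lemma}\label{l:inverse}
Suppose the graph is $2$-regular. Let $\sigma^\flat$ be the sum $\sigma$ with at most three prescribed terms left out. For a small constant $c$, put $\vartheta=c/(\Xi x)$ and
\[
Q^\flat=\Big(1+\max\big(\Im\sigma^\flat,(2\Lambda)^{-1}\big)^{-8}\Big)\one\{\Im\sigma^\flat<\vartheta\}.
\]
Then $\sE_vQ^\flat\le C\Xi^{51}x^8/m$.
\end{lemma}
\begin{proof}
All terms of $\sigma^\flat$ have nonnegative imaginary part. Reserve forty of the targets.

If $x\ge1/2$, each other target has $\Im a\ge c_0/2$ with probability at least $1/4-1/100-\sE|\xi-1|-o(1)\ge1/5$. If $x<1/2$, the number of selected edges with $\Im b\ge c_0/2$ has mean at least $m\xi/(3x)$, by \eqref{e:rates}. In both cases Chernoff's bound shows that the unreserved terms contribute at least $\vartheta$ to $\Im\sigma^\flat$, outside probability $e^{-cm/(\Xi x)}$.

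For $t\ge(2\Lambda)^{-1}$, a reserved target has $\Im a\le mt$ with probability at most $4m^{5/4}t^{1/4}/x$. By independence,
\[
\sP_v(\Im\sigma^\flat<\vartheta,\ \Im\sigma^\flat\le t)\le e^{-cm/(\Xi x)}\min(1,Cm^{50}t^{10}x^{-40}).
\]
Integrating against $t^{-9}dt$ gives $\sE_vQ^\flat\le Cm^{50}x^{-40}e^{-cm/(\Xi x)}$. Now use $e^{-u}\le Cu^{-51}$.
\end{proof}

It follows that, for a $2$-regular graph and $t\ge1/\Lambda$,
\begin{equation}\label{e:moments}
\sE_v\chi(|a^*|+|b^*|)^8\le C\Xi^{51}x^8,\qquad\sP_v(\Im(z+\sigma)\le t)\le C\Xi^{51}t^8.
\end{equation}
When $\eta=1$, both bounds are trivially true for every graph, once the factor $x^8$ is dropped.

\begin{proof}[Proof of Lemma~\ref{l:nonlinear}]
By \eqref{e:transfer} and \eqref{e:moments}, $\sE(|a|^8+|b|^8)\le C$. With \eqref{e:rates}, this gives
\[
\sE_v|a_{u_1}|\le C/x,\qquad\sE_v|\sigma|\le C\Xi/x,\qquad\Var_v\sigma\le C\Xi/(mx).
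\]
Let $\Lambda^{-2}\le t\le1$. If $\Im a^*\le2t$, then $\Im(z+\sigma)\le2t^{1/3}$ or $|z+\sigma|\ge t^{-1/3}$. Hence
\[
\sP_v(\Im a^*\le2t)\le C\Xi^{51}t^{8/3}+(C\Xi t^{1/3}/x)^{3/4}.
\]
By H\"older's inequality, $\sE\,\Xi^2x^{-3/4}\le C$. So \eqref{e:transfer} gives $\sE[\xi;\Im a\le t]\le Ct^{1/4}+N^{-c}\le mt^{1/4}$. This is the second condition of $1$-regularity.

Next, $|a^*-b^*|=|a^*b^*a_{u_1}|/m$, which is $o_m(1)$ in $\sP$-probability. By \eqref{e:transfer} and the moment bound, $\sE|a-b|=o_m(1)$. Put $\hat\gamma=\sE a$. Then \eqref{e:rates} gives
\[
x\,\sE_v\sigma=\sE[\xi a;x'<x]+\xi\,\sE[b;x'>x]+o(\Xi)=\hat\gamma+O(|\xi-1|)+o_m(1)\Xi .
\]
Together with the variance bound, this shows that $\sigma-\hat\gamma/x$ is $o_m(1)$ in probability.

The hypothesis implies $\eta+\Im\hat\gamma\ge c$, and so $|z+\hat\gamma/x|\ge c$. Therefore $a^*$ and $b^*$ are within $o_m(1)$ of $-x/(zx+\hat\gamma)$ in probability. By \eqref{e:transfer} and the moment bound, the same holds for $a$ and $b$ in $L^1(\sP)$. Averaging gives $\hat\gamma=F_z(\hat\gamma)+o_m(1)$.

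The pair $(z,\hat\gamma)$ lies in a fixed compact set on which $F$ is continuous. Uniqueness in Lemma~\ref{l:mf} thus forces $\hat\gamma=\gamma(z)+o_m(1)$. This proves the displayed estimate of the lemma. Markov's inequality then gives the first condition of $1$-regularity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:linear}]
If $G^\sharp=\overline G$, let $\kappa=\sE y/\sE\Im a$, and subtract $\kappa\Im a$, $\kappa\Im b$, $\kappa\Im a^*$, $\kappa\Im b^*$ from $y,\hat y,y^*,\hat y^*$. Since $\Im a^*=|a^*|^2(\eta+\Im\sigma)$, the recursion \eqref{e:rec} still holds, with $(1-\kappa)\eta+\Theta$ in place of $\eta+\Theta$. In this case we now have $\sE y=0$.

In both cases, put
\[
Y^2=\sE(1+\xi)(|y|^2+|\hat y|^2),\qquad\mu(x)=\sE[y;x'<x]+\sE[\hat y;x'>x],\qquad h(x)=g(x)g(x)^\sharp/x.
\]
Write $\Theta=\sum\theta_k$ as a sum of independent terms, one for each target and one for each edge that may be selected. By \eqref{e:rates} and Lemma~\ref{l:env},
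\[
|x\sE_v\Theta-\mu(x)|\le(|\xi-1|+o_m(1)\Xi)Y,\qquad\Var_v\Theta\le\frac{C\Xi Y^2}{mx},\qquad\sE_v\Big(\sum|\theta_k|\Big)^2\le\frac{C\Xi^2Y^2}{x^2}.
\]
For any $k,l$ we have $\chi|a^*|^4\one\{\Im\sigma<\vartheta\}\le Q^\flat$, where $\sigma^\flat$ leaves out the terms $k$ and $l$. This $Q^\flat$ is independent of $(\theta_k,\theta_l)$. On the event $\Im\sigma<\vartheta$ we expand the square, and Lemma~\ref{l:inverse} gives
\[
\sE_v\chi|a^*|^4|\Theta-\sE_v\Theta|^2\le\vartheta^{-4}\Var_v\Theta+\frac{C\Xi^{51}x^8}m\,\sE_v\Big(\sum|\theta_k|\Big)^2\le\frac{C\Xi^{53}Y^2}m .
\]
Also $\sE\chi(1+\xi)|a^*a^{*\sharp}/x-h|^2=o_m(1)$. Indeed, the integrand is small in probability by Lemma~\ref{l:nonlinear}, and it has bounded second moment by \eqref{e:moments}.

Let $\mathcal E$ stand for any quantity of the form $o_m(1)Y+C\eta+N^{-c}$. The estimates above, and their analogues for $\hat y^*$, give
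\[
\sE\chi(1+\xi)\big(|y^*-h\mu|^2+|\hat y^*-h\mu|^2\big)\le\mathcal E^2 .
\]
Apply \eqref{e:transfer} to $|y-\hat y|$. This shows that $\sE|y-\hat y|\le\mathcal E$, and hence $\sup_x|\mu(x)-\sE y|\le\mathcal E$. Since $h$ is bounded and Lipschitz, a second use of \eqref{e:transfer} gives
\[
\sE(1+\xi)\big(|y-h\,\sE y|^2+|\hat y-h\,\sE y|^2\big)\le\mathcal E^2 .
\]
If $G^\sharp=G$, then $\sE h=F_z'(\gamma)+o(1)$, so Lemma~\ref{l:mf} gives $|\sE y|\le\mathcal E$. In the other case $\sE y=0$. Thus $Y\le\mathcal E$ in both cases, and we absorb the term $o_m(1)Y$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:bounds}}
We linearize a squared norm by a Gaussian integral, a device used for resolvents in \cite{BG13}. If $X$ is a random real vector, $\mathbf g$ is an independent standard Gaussian vector, and $\lambda>0$, then
\begin{equation}\label{e:gauss}
\PP(\|X\|^2\le1/\lambda)\le2\E e^{-\lambda\|X\|^2/2}\le2\E_{\mathbf g}\big|\E_Xe^{\ii\sqrt\lambda\,\mathbf g\cdot X}\big|.
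\end{equation}

\smallskip\noindent\emph{Step 1: young columns.}
Fix a height of the ladder, an edge $e$ (possibly fictitious), a set $J$ of at most $r+1$ vertices, and a young $v\in J$. Delete $e$. Let $K$ be the resolvent after $J$ is also deleted, and let $h_j$ be the $j$th column of the matrix, restricted to $J^c$. We claim that the probability that the graph is $1$-regular and
\begin{equation}\label{e:dist}
\dist\big((\Im K)^{1/2}h_v,\ \operatorname{span}\{(\Im K)^{1/2}h_j:j\in J\setminus\{v\}\}\big)^2\ge n^{-14\delta}
\end{equation}
fails is at most $2(2n^{-\delta})^{m-1}$.

Condition on all edges except the out-edges of $v$. This determines $K$ and the orthogonal projection $P$ onto the span. Put $X_u=(1-P)(\Im K)^{1/2}\be_u$, with $X_u=0$ for $u\in J$. Call $u$ \emph{good} if $\|X_u\|^2\ge n^{-12\delta}/2$ and $x_u\ge N^{-1/2}$.

The Gram matrix of the $X_u$ has norm at most $1/\eta$, and differs from $\Im G$ by a matrix of rank $O(r)$. If the graph is $1$-regular, then (R2) shows that the vertices that are not good have $p(v,\cdot)$-mass at most $2n^\delta(mn^{-3\delta}+N^{-c})\le n^{-\delta}$. This mass is determined by the conditioning, so we may assume the bound.

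Let $\lambda=n^{13\delta}$ and $\phi(\mathbf g)=\sum_{u\text{ good}}p(v,u)e^{\ii\sqrt\lambda\,\mathbf g\cdot X_u}$. Then $|\E\phi|\le e^{-n^\delta/4}$. By the Cauchy--Schwarz inequality, the squared Lipschitz constant of $\phi$ is at most
\[
\lambda\eta^{-1}\max_{u\text{ good}}p(v,u)\le n^{15\delta}N^{-1/2}.
\]
Gaussian concentration gives $\|\phi\|_{L^{m-1}}\le n^{-\delta}$. The left side of \eqref{e:dist} equals $\|X\|^2/m$, where $X$ is a fixed vector plus at least $m-1$ independent vectors $X_u$ with $u\sim p(v,\cdot)$. So \eqref{e:gauss} proves the claim.

As $m\gg r/\delta$, a union bound lets us assume \eqref{e:dist} for all choices. We also assume $\mathcal D$.

\smallskip\noindent\emph{Step 2: upper bounds.}
Let $K$ now be a resolvent as in (1), at a height of the ladder. For young $v$, the Schur complement formula and \eqref{e:dist} give $|K_{vv}|\le n^{14\delta}$.

An old vertex $v$ has a witness $i$ that survives the deletion together with its edge to $v$. Summing over the other surviving edges $ij$ at $i$, we have
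\[
K\be_v=\sqrt m(\be_i+zK\be_i)-\sum_jK\be_j .
\]
There are at most $2n^\delta$ terms, and every $j$ is young. By (R1), $\Im K_{vv}\le n^{17\delta}$. Up to a factor of $2$, this bound extends to all heights in $[\eta/2,1]$. Integrating the derivative bound in (R1) from height one proves (1).

\smallskip\noindent\emph{Step 3: lower bounds.}
Let $K=G^{(J\cup J_0)}$, and let $h$ have columns $h_j$, $j\in J$. Then $G^{(J_0)}_J=-Q^{-1}$, where $Q=z-H_J+h^TKh$. By (1) and the degree bound, $\|Q\|\le n^{O(\delta)}$. By \eqref{e:dist}, $\Im Q\succeq n^{-14\delta}/r$. Since $\Im(-Q^{-1})=(Q^{-1})^*(\Im Q)Q^{-1}$, this proves (2). \qed

\section{Moving Edges between Hubs}\label{s:hubs}
We now turn to the scale of the eigenvalue spacing. Section~\ref{ss:hubres} shows that the resolvent hardly distinguishes one hub from another. Section~\ref{ss:ibp} derives an approximate loop equation for two weighted traces, and Section~\ref{ss:que} gives the estimate needed to remove the weights.

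Let $d=n^{\delta_1}$ and $T=\lfloor n/d^2\rfloor$. The \emph{hubs} are the vertices of $U=\{T+1,\dots,2T\}$. They are old, and $x_u\asymp1/d$ on $U$. Let $\mathcal S$ be the set of edges with source greater than $2T$ and target in $U$. Given $\mathcal S$ and all other targets, the targets of the edges in $\mathcal S$ are independent, with common law
\[
q_u=\varphi_u\Big/\sum_{u'\in U}\varphi_{u'},\qquad u\in U.
\]
We regard $q$ as a vector in $\mathbb R^n$, and put $f_u=\be_u-q$.

\subsection{The Resolvent at the Hubs}\label{ss:hubres}
\begin{lemma}\label{l:hub}
Let $\mathcal P=\{\be_i:i\le n\}\cup\{\sqrt df_u:u\in U\}$. It is very likely that, for all $p,p'\in\mathcal P$,
\[
|G_{pp'}|\le n^{O(\delta)}\ \text{ on }\DD,\qquad|G_{pp'}|\le n^{2\delta_0}\ \text{ for }|E|\le L+1,\ n^{-1-\delta}\le\eta\le1.
\]
\end{lemma}
\begin{proof}
Fix $z\in\DD$ and distinct $u,u'\in U$, and put $f=\be_u-\be_{u'}$. We first show that $|G_{ff}|\le n^{O(\delta)}/d$ is very likely. The argument is a small-ball estimate in the manner of Hal\'asz \cite{Hal77}.

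Condition on the set of edges of $\mathcal S$ with target in $\{u,u'\}$, and on all other targets. Each of these edges then picks $u$ independently, with a probability $\beta$ satisfying $\beta(1-\beta)\ge n^{-\delta}$. Let $K=G^{(\{u,u'\})}$, and let $h_u,h_{u'}$ be the two columns of $H$ restricted to the other vertices. The conditioning determines $K$ and $h_u+h_{u'}$. Let $P$ project onto $(\Im K)^{1/2}(h_u+h_{u'})$, and put $X_i=(1-P)(\Im K)^{1/2}\be_i$.

Let $I$ be the set of young sources of these edges, and let $k=r-4$. The following properties are determined by the conditioning, and are very likely by Proposition~\ref{p:all} and the count of witnesses:
\[
|I|\ge dn^{-\delta},\qquad\max_i\|X_i\|^2\le\Lambda,\qquad\Im K_J\succeq n^{-O(\delta)}\ \text{ for all }J\subset I\text{ with }|J|=k+2.
\]
By the last property, for a suitable $C$, at most $k+1$ of the vectors $X_i$, $i\in I$, lie within $n^{-C\delta}$ of any given $k$-dimensional subspace. Let $\gamma_1\ge\gamma_2\ge\cdots$ be the eigenvalues of $\Gamma=\sum_{i\in I}X_iX_i^T$. It follows that $\tau:=\sum_{j>k}\gamma_j\ge dn^{-O(\delta)}$. The $\gamma_j$ in each residue class of $j$ modulo $k$ have sum at least $\tau/k$. Hence $\det(1+t\Gamma)\ge(t\tau/k)^k$ for $t>0$.

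Apply \eqref{e:gauss} to $X=(1-P)(\Im K)^{1/2}h_u$, with $\lambda=n^{C'\delta}/d$ and $C'$ large. Since $\lambda\Lambda\le d^{-1/2}$, all phases $\sqrt{\lambda/m}\,\mathbf g\cdot X_i$ lie in $[-\pi,\pi]$, outside probability $e^{-d^c}$. For such phases, $|1-\beta+\beta e^{\ii\theta}|\le e^{-c\beta(1-\beta)\theta^2}$. Therefore
\[
\PP(\|X\|^2\le1/\lambda)\le2\det(1+cn^{-\delta}\lambda\Gamma/m)^{-1/2}+2e^{-d^c}\le n^{-\delta k/2}.
\]
So $\|X\|^2>1/\lambda$ is very likely.

Write $G_{\{u,u'\}}=-Q^{-1}$ and $\zeta=Q^{-1}(1,-1)^T$, so that $G_{ff}=\zeta_2-\zeta_1$. The Schur complement formula gives
\[
\Im G_{ff}=\zeta^*(\Im Q)\zeta\ge\|(\Im K)^{1/2}(\zeta_1h_u+\zeta_2h_{u'})\|^2\ge|G_{ff}|^2\|X\|^2 .
\]
Thus $|G_{ff}|\le\lambda$. A union bound over pairs and over a grid makes this simultaneous on $\DD$.

Each $f_u$ is a convex combination of differences $\be_u-\be_{u'}$. Polarization therefore proves the first bound when $p,p'$ are both of the form $\sqrt df_u$, and \eqref{e:apriori} proves it when both are coordinate vectors. In the mixed case we use $|G_{p\be_i}|\le\|Gp\|$ at height one and integrate (R1). Below the height $n^{-1+\delta_0}$, (R1) gives $\Im G_{pp}\le n^{\delta_0+O(\delta)}$, and we integrate once more.
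\end{proof}

\subsection{Integration by Parts}\label{ss:ibp}
Let $D_{\mathcal S}$ be the diagonal matrix whose $i$th entry counts the edges of $\mathcal S$ with source $i$. Define
\[
\mathcal C=\sum_uq_uf_uf_u^T=\operatorname{diag}(q)-qq^T,\qquad A_1=\frac n{mTd}D_{\mathcal S},\qquad A_2=nd\,\mathcal C.
\]
Both $A_1$ and $A_2$ have norm at most $d^4$.

Consider a point $z$ and boundedly many points $z_j$, all with real part in $[-L-1,L+1]$ and imaginary part of modulus between $n^{-1-\delta}$ and $1$. Let $B_j\in\{1,A_1,A_2\}$, where $B_j=1$ unless $n|\Im z_j|\ge d^4$. Put $G=G(z)$ and $G_j=G(z_j)$. Let $\Phi$ be a $C^2$ function of the traces $\av{B_jG_j}$. The conjugate of such a trace is the trace at $\bar z_j$. We include these conjugates in the list, and write $\partial_j$ for the Wirtinger derivatives.

\begin{proposition}\label{p:ibp}
We have
\[
\Big|\E\Big[\Big(1+\av{A_1G}\av{A_2G}+\frac{\Tr A_1GA_2G}{n^2}\Big)\Phi+2\sum_j\frac{\Tr A_1GA_2G_jB_jG_j}{n^3}\,\partial_j\Phi\Big]\Big|\le\frac{n^{O(\delta_0)}}{\sqrt d}\|\Phi\|_{C^2}.
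\]
\end{proposition}
\begin{proof}
Assume $\|\Phi\|_{C^2}=1$. All quantities below are bounded by a fixed power of $n$. So we may estimate the errors on the event that $\mathcal D$ and Lemma~\ref{l:hub} hold.

Write $e^+$ and $e^-$ for the source and target of $e$. For $u\in U$ we have $H\be_u=m^{-1/2}\sum_{e\in\mathcal S:\,e^-=u}\be_{e^+}+r_u$. The vectors $r_u$ come from the out-edges of $U$, so $\sum_u\|r_u\|_1\le2\sqrt mT$. Since $GH=1+zG$,
\begin{equation}\label{e:sum}
\frac1{\sqrt m}\sum_{e\in\mathcal S}f_{e^-}^TG\be_{e^+}=\sum_{u\in U}\big(1-q_u+f_u^TG(z\be_u-r_u)\big)=T\big(1+O(n^{3\delta_0}d^{-1/2})\big).
\end{equation}

Condition on $\mathcal S$, which fixes $A_1$. Take $e\in\mathcal S$, and put $i=e^+$ and $f=f_{e^-}$. Let
\[
H_\theta=H-(1-\theta)m^{-1/2}(\be_if^T+f\be_i^T),\qquad0\le\theta\le1 .
\]
The matrix $H_0$ is independent of $f$, and $f$ has mean zero and covariance $\mathcal C$. By a Neumann series, the resolvents of $H_\theta$ obey the second bound of Lemma~\ref{l:hub} up to a factor of $2$. By (R1), also $n^{-1}|(G_jB_jG_j)_{pp'}|\le n^{3\delta_0}$ for $p,p'\in\mathcal P$.

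Let $\ell(\theta)$ be the value of $m^{-1/2}(f^TG\be_i)\Phi$ at $H_\theta$. Each term of $\ell''$ contains three copies of $f$, so $|\ell''|\le n^{O(\delta_0)}d^{-3/2}$. When we average over $f$, the term $\ell(0)$ gives zero, and $\ell'(0)$ gives the value at $H_0$ of
\[
-\frac1m\Big[\big(G_{ii}\Tr\mathcal CG+(G\mathcal CG)_{ii}\big)\Phi+\frac2n\sum_j(G\mathcal CG_jB_jG_j)_{ii}\,\partial_j\Phi\Big].
\]
The $\theta$-derivative of this expression again contains three vectors $f_u$. So we may evaluate it at $H$ instead, at the same cost.

Now sum over $e\in\mathcal S$, divide by $T$, and compare with \eqref{e:sum}. The total error is as stated, because $|\mathcal S|\le2Tdn^\delta$ on $\mathcal D$.
\end{proof}

\subsection{Overlaps of Eigenvectors}\label{ss:que}
Fix $E_0\in[-L,L]$. From now on $N=n^{\varepsilon/2}$, $\eta_0=N/n$, and $z_0=E_0+\ii\eta_0$. Greek subscripts denote matrix entries in an orthonormal eigenbasis of $H$. For $i=1,2$, put
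\[
\hat M=M_n(z_0),\quad X_i=\av{A_iG(z_0)},\quad\kappa_i=\frac{\Im X_i}{\Im\hat M},\quad A_i^\circ=A_i-\kappa_i,\quad\omega_\alpha=\frac{\eta_0^2}{|\lambda_\alpha-z_0|^2}.
\]
\begin{lemma}\label{l:que}
It is very likely that, for $i=1,2$,
\[
\sum_{\alpha,\beta}|(A_i^\circ)_{\alpha\beta}|^2\sqrt{\omega_\alpha\omega_\beta}+\sum_\alpha|(A_i^\circ)_{\alpha\alpha}|\,\omega_\alpha\le N^{1-c}.
\]
\end{lemma}
\begin{proof}
First let $A$ be an observable. Take $\kappa$ from Lemma~\ref{l:linear} at $z_0$, and put $B=A-\kappa$. We have $(\Im G)B(\Im G)=\frac12\Re(GB\overline G-GAG+\kappa G^2)$. Proposition~\ref{p:all} bounds the diagonals of all three terms, so
\[
\sum_{\alpha,\beta}|B_{\alpha\beta}|^2\omega_\alpha\omega_\beta=\eta_0^2\Tr B(\Im G)B(\Im G)\le N^{1-c}.
\]
By \eqref{e:apriori}, $\sum\omega_\alpha\asymp N$. Let $t=N^{c/3}$, and call $\alpha$ \emph{far} if $|\lambda_\alpha-E_0|>t\eta_0$. Using \eqref{e:apriori} at height $t\eta_0$, the far $\omega_\alpha$ have sum at most $CN/t$.

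In the sum $\sum|B_{\alpha\beta}|^2\sqrt{\omega_\alpha\omega_\beta}$, the pairs with no far index contribute at most $2t^2N^{1-c}$. The others contribute at most $CNt^{-1/2}$, by Cauchy--Schwarz and $\|B\|\le2$. So this sum is at most $N^{1-c'}$. Cauchy--Schwarz then gives $\sum|B_{\alpha\alpha}|\omega_\alpha\le CN^{1-c'/2}$.

The matrix $A_1$ is a multiple of an observable, and $A_2$ is such a multiple plus a matrix of rank one. The multipliers and the norms are $n^{O(\delta_1)}$, and $\delta_1\ll\varepsilon$. Hence both bounds hold for $A_i-\kappa_i'$, with some real $\kappa_i'$ and a smaller $c$. Finally,
\[
\kappa_i-\kappa_i'=\frac{\sum_\alpha(A_i-\kappa_i')_{\alpha\alpha}\omega_\alpha}{\sum_\alpha\omega_\alpha}=O(N^{-c}),
\]
so we may replace $\kappa_i'$ by $\kappa_i$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}
We first treat a single short window. Let $E_0\in[-L,L]$ depend arbitrarily on $n$, and let $E$ be uniform on $[E_0-\eta_0,E_0+\eta_0]$, independently of $\cG$. Put $\varrho=\pi\rho(E_0)$ and $t_\alpha=n\varrho(\lambda_\alpha-E)$.

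\begin{proposition}\label{p:window}
The process $\{t_\alpha\}$ converges in distribution to $\Sine$.
\end{proposition}
\begin{proof}
Set $z(w)=E+w/(n\varrho)$ and
\[
s(w)=\frac{M_n(z(w))-\Re M(E_0)}{\varrho}=\sum_\alpha\frac1{t_\alpha-w}-\frac{\Re M(E_0)}\varrho .
\]
We verify the hypotheses of Theorem~\ref{t:BH}. All points $w,w',w_j$ range over a compact subset of $\mathbb C\setminus\mathbb R$, on which constants may depend. We have $|s(w)|\le C|s(w')|$, and $s'(w)$ and $\partial_{w'}s[w,w']$ are $O(\Im s(\ii))$. We write $\bar\E$ for the average over $E$ alone.

\smallskip\noindent\emph{Step 1: the scale $\eta_0$.}
It is very likely that $|X_1|,|X_2|\le n^{O(\delta)}$, by Lemma~\ref{l:hub}. Likewise $\Im X_1\ge n^{-O(\delta)}$, by Lemma~\ref{l:bounds}(2) applied to the witnesses of the hubs.

By (R1), the squared Hilbert--Schmidt norms of $G(z_0)$ and $G(z(w))$ are at most $Cn^2/N$ and $n^{2+3\delta_0}$. So in Proposition~\ref{p:ibp}, the coefficient of $\partial_j\Phi$ is at most $n^{O(\delta_1)}/N$ whenever $z_j\in\{z_0,\bar z_0\}$. When $z=z_0$, the same bound holds for $n^{-2}\Tr A_1GA_2G$.

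Apply the proposition with $z=z_0$ and $\Phi=\overline{1+X_1X_2}$, smoothly cut off outside the range $|X_i|\le n^{O(\delta)}$. This gives
\begin{equation}\label{e:meso}
\E|1+X_1X_2|^2\le d^{-1/3}.
\end{equation}
Hence, outside probability $O(d^{-1/9})$, we have $|1+X_1X_2|\le d^{-1/9}$, and therefore $n^{-O(\delta)}\le\kappa_1\kappa_2\le n^{O(\delta)}$. Choose a function $\Upsilon$ of $(X_1,X_2,\hat M)$ with $\|\Upsilon\|_{C^2}\le n^{O(\delta)}$ that equals $(\kappa_1\kappa_2)^{-1}$ on this event.

\smallskip\noindent\emph{Step 2: removing the weights.}
Direct integration gives
\[
\bar\E(1+|t_\alpha|)^{-1}\le C\sqrt{\omega_\alpha}\,\frac{\log n}N,\qquad\bar\E(1+|t_\alpha|)^{-2}\le\frac{C\omega_\alpha}N .
\]
By the first bound and Lemma~\ref{l:que},
\[
\bar\E\big|\av{A_i^\circ G(z(w))}-\av{A_i^\circ G(z_0)}\big|\le C\sum_\alpha|(A_i^\circ)_{\alpha\alpha}|\sqrt{\omega_\alpha}\ \bar\E(1+|t_\alpha|)^{-1}\le N^{-c}.
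\]
The trace $\av{A_i^\circ G(z_0)}$ is real, by the definition of $\kappa_i$. Put $\zeta=M_n(z(w))-\Re\hat M$, and write $\approx$ for equality up to $N^{-c}$ in $L^1(\bar\E)$ on a very likely event. We have shown that $\av{A_iG(z(w))}\approx\Re X_i+\kappa_i\zeta$. Both sides are at most $n^{O(\delta_0)}$, so
\begin{equation}\label{e:quad}
1+\av{A_1G(z(w))}\av{A_2G(z(w))}\approx1+(\Re X_1+\kappa_1\zeta)(\Re X_2+\kappa_2\zeta).
\end{equation}
The right side is a real quadratic polynomial in $\zeta$, and it takes the value $1+X_1X_2$ at $\zeta=\ii\Im\hat M$. It therefore equals
\begin{equation}\label{e:quad2}
\kappa_1\kappa_2\big(\zeta^2+(\Im\hat M)^2\big)+O\big(|1+X_1X_2|(1+|\zeta|)\big).
\end{equation}

Next, $\bar\E(1+|t_\alpha|)^{-1}(1+|t_\beta|)^{-1}\le C\sqrt{\omega_\alpha\omega_\beta}/N$. Expand $A_i=\kappa_i+A_i^\circ$ in the eigenbasis, and use Lemma~\ref{l:que} with Cauchy--Schwarz. For $k=1,2$ this gives
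\begin{equation}\label{e:two}
n^{-k-1}\Tr A_1G(z(w))A_2G(z(w'))^k\approx\kappa_1\kappa_2\varrho^{k+1}\sum_\alpha\frac1{(t_\alpha-w)(t_\alpha-w')^k}.
\end{equation}
The sum is $s'(w)$ when $k=1$ and $w'=w$. It is $\partial_{w'}s[w,w']$ when $k=2$.

\smallskip\noindent\emph{Step 3: the loop equations.}
Let $\Psi$ be a fixed Schwartz function of finitely many values $s(w_j)$, $j\ge2$, one of which is $s(\ii)$. As before, their conjugates are included in the list. For each $E$, apply Proposition~\ref{p:ibp} with $z=z(w_1)$ and $\Phi=\Psi\Upsilon$. The terms with a derivative of $\Upsilon$ are negligible by Step 1. In the other terms we insert \eqref{e:quad}--\eqref{e:two}.

The quantity $(1+|s(\ii)|)^2(|\Psi|+|\nabla\Psi|)$ is bounded. So the error in \eqref{e:quad2}, and the event on which $\kappa_1\kappa_2\Upsilon\ne1$, contribute at most $n^{O(\delta)}d^{-1/9}=o(1)$, by \eqref{e:meso}. By \eqref{e:apriori} and \eqref{e:local}, we may also replace $\hat M$ by $M(E_0)$. After division by $\varrho^2$ we obtain, uniformly in the $w_j$,
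\begin{equation}\label{e:loop}
\E\Big[\big(1+s(w_1)^2+s'(w_1)\big)\Psi+2\sum_j\partial_{w_j}s[w_1,w_j]\,\partial_j\Psi\Big]\to0 .
\end{equation}

\smallskip\noindent\emph{Step 4: the cutoff.}
For $K\ge1$, let $\chi_K=\exp(-|s(\ii)|^2/K)$ and $\Psi=\chi_K\prod_{j=2}^ps(w_j)$. On the range $|s(w_j)|\le C|s(\ii)|$ this agrees with a Schwartz function, so \eqref{e:loop} applies. The terms in which $\chi_K$ is differentiated are bounded by
\[
CK^{-1}\E\chi_K\max_{j\le p}|s(w_j)|^{p+1}.
\]
By a diagonal argument, we can choose $K=K_n\to\infty$ so slowly that \eqref{e:loop} remains true for every $p$ and every compact set. Let $\Omega_n$ be the event that an independent uniform variable on $[0,1]$ is less than $\chi_{K_n}$. Then the identity in Theorem~\ref{t:BH} holds. The moment condition holds because $|s(w)|\le Cn$.

It remains to show that $s(\ii)$ is tight, so that $\PP(\Omega_n)\to1$. The function $\Re\sqrt{-\ii M_n}$ is harmonic on the upper half-plane and is comparable to $|M_n|^{1/2}$. The Poisson formula at $z_0$ gives $\bar\E|M_n(z(\ii))|^{1/2}\le C|\hat M|^{1/2}$, and \eqref{e:apriori} bounds the right side.
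\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Up to a fraction $o(1)$ of its length, $I_n$ is a disjoint union of windows $[E_0-\eta_0,E_0+\eta_0)$. Proposition~\ref{p:window} holds for every sequence $E_0$, so it holds uniformly over these windows. Also $\rho(E)/\rho(E_0)\to1$ uniformly. This proves (1).

By \eqref{e:local}, with probability $1-o(1)$ every such window contains $(2+o(1))N\rho(E_0)$ eigenvalues, and every gap meeting $[-L,L]$ has length $o(\eta_0)$. So it suffices to prove (2) for one window, with $E_0$ an arbitrary sequence.

Let $\Pi_n$ be the conditional law of $\{t_\alpha\}$ given $\cG$. Its mean converges to $\Sine$, so the random measures $\Pi_n$ are tight. A fixed translation changes $\Pi_n$ by $O(1/N)$ in total variation. Hence every subsequential limit is a random translation invariant law with mean $\Sine$. The Pfaffian kernel of $\Sine$ decays at infinity \cite{Meh04}, so $\Sine$ is mixing, and thus extremal among translation invariant laws. It follows that $\Pi_n\to\Sine$ in probability.

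Let $\nu_n$ be the empirical gap distribution in the window. The $\Pi_n$-probability of having no point in $[0,\pi t]$ equals $\int(s-t)_+\,\nu_n(ds)+o(1)$. So this integral converges in probability to $\int(s-t)_+\,\nu(ds)$, for every $t>0$. These functions of $t$ are convex, so their derivatives converge too. That is, $\nu_n(t,\infty)\to\nu(t,\infty)$ in probability for all $t>0$, which proves (2).
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:mf}}\label{a:mf}
We have $\Im F_z>0$ wherever $F_z$ is defined. A holomorphic self-map of the upper half-plane other than the identity has at most one fixed point, which gives uniqueness. For $\eta>0$, the map $F_z$ is continuous and sends $\{\Im\gamma\ge0,\ |\gamma|\le1/\eta\}$ to itself, so a fixed point exists. Taking imaginary parts in $\gamma=F_z(\gamma)$ gives
\begin{equation}\label{e:ward}
\int_0^1\frac{x\,dx}{|zx+\gamma|^2}\le1,
\end{equation}
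and then $|\gamma|\le1$ by Cauchy--Schwarz.

Suppose that $z_k\to z$ and that $\gamma(z_k)$ tends to a real number $\gamma$. Then $z$ is real, since otherwise $\gamma=F_z(\gamma)$ would have positive imaginary part. By Fatou's lemma \eqref{e:ward} holds in the limit, so $zx+\gamma$ has no zero on $[0,1]$. We may therefore pass to the limit, and get $\gamma=-\int_0^1x(zx+\gamma)^{-1}dx$. The two sides have opposite signs, which is impossible. Hence $\Im\gamma\ge c$.

Existence for $\eta=0$ now follows by taking limits, and continuity follows from uniqueness. Finally, put $\zeta=zx+\gamma$. By \eqref{e:ward},
\[
\Re(1-F_z'(\gamma))\ge\int_0^1x\big(|\zeta|^{-2}-\Re\zeta^{-2}\big)dx=2\int_0^1\frac{x(\Im\zeta)^2}{|\zeta|^4}dx\ge c .
\]
This completes the proof. \qed

\end{document}
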